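# Kodaira vanishing fails for varieties that lift to the Witt vectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be an algebraically closed field of characteristic $p>0$. By Deligne, Illusie and Raynaud, Kodaira vanishing holds for smooth projective $k$-varieties of dimension at most $p$ that lift to $W_2(k)$. We show that this bound is optimal for every $p$. In every dimension $d>p$ there is a smooth projective scheme $X$ over $W(k)$ with an ample line bundle $L$ such that $H^i(X_k,L^{-1})\neq0$ for all $p\le i<d$. We also show that Kodaira vanishing holds for all surfaces that lift to a given complete discrete valuation ring of mixed characteristic if and only if its ramification index is less than $p$. The examples are Godeaux–Serre approximations of classifying stacks of finite flat group schemes over a projective base.

## 1. Introduction

Throughout, $k$ is algebraically closed of characteristic $p>0$ and $W=W(k)$. We let $R$ be a complete discrete valuation ring of characteristic $0$ with residue field $k$, uniformizer $\pi$ and absolute ramification index $e$. A *family of dimension $d$ over $R$* is a smooth projective $R$-scheme with geometrically connected fibres of dimension $d$.

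### Known results

Kodaira vanishing asserts that $H^i(Y,L^{-1})=0$ for $i<\dim Y$, where $Y$ is smooth and projective and $L$ is ample. It fails in characteristic $p$, by Raynaud [Ra]; see also [LR], [Mu], [To]. The basic positive result is the theorem of Deligne, Illusie and Raynaud [DI, Cor. 2.8]: if $Y$ lifts to $W_2(k)$, then

$$H^j(Y,\Omega^i_Y\otimes L^{-1})=0\qquad\text{for } i+j<\min(\dim Y,\,p).\tag{1.1}$$

This leaves open whether liftable varieties of dimension greater than $p$ satisfy Kodaira vanishing.

Beyond that bound, vanishing has been proved under stronger hypotheses. Achinger and Suh [AS] proved it for $F$-split $(p+1)$-folds, Petrov [P2] for quasi-$F$-split varieties, and Ishizuka and Yoshikawa [IY] for Hodge–Tate split varieties. Bhatt [Bh] proved a version up to finite covers in mixed characteristic.

In the negative direction, Petrov [P1] constructed a $W$-liftable $(p+1)$-fold whose de Rham complex does not decompose. This shows that the proof of (1.1) does not extend. It does not decide the vanishing statement, for which decomposability is only a sufficient condition. Totaro observed that relative Kawamata–Viehweg vanishing can fail in mixed characteristic; see [BM+, footnote 1]. To my knowledge, no $W_2(k)$-liftable counterexample to Kodaira vanishing, or even to Akizuki–Nakano vanishing, was known.

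### New results

**Theorem A.** *For every prime $p$, every $d\ge p+1$ and every $N\ge1$, there are a family $X$ of dimension $d$ over $W$ and an ample line bundle $L$ on $X$ such that*

$$\dim_k H^i(X_k,L^{-1})\ge N\qquad\text{for all } p\le i\le d-1 .$$

Thus Kodaira vanishing fails in every degree and dimension not covered by (1.1), even when both the variety and the line bundle lift to $W$.

For ramified lifts, vanishing can already fail for surfaces. We determine exactly when.

**Theorem B.**

1. *Suppose $e\ge p$. For every $d\ge2$ and $N\ge1$ there are a family $X$ of dimension $d$ over $R$ and an ample line bundle $L$ on $X$ with $\dim_kH^i(X_k,L^{-1})\ge N$ for all $1\le i\le d-1$.*
2. *Suppose $e\le p-1$. Then $H^1(X_k,L^{-1})=0$ for every family $X$ of dimension at least $2$ over $R$ and every ample line bundle $L$ on $X_k$.*

**Corollary C.** *Let $(X,L)$ be as in Theorem A with $d=p+1$, and let $X_\eta$ be the generic fibre.*

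1. *We have $h^0(X_k,K_{X_k}\otimes L)\ge h^0(X_\eta,K_{X_\eta}\otimes L)+N$.*
2. *The sheaf $\Omega^p_{X_k}$ contains an ample invertible subsheaf.*

For $2\le e\le p-1$, the theorems place the lowest degree in which vanishing can fail between $2$ and $p$. We do not determine it.

### Method

Kothari [Ko] obtains large jumps in Hodge and de Rham cohomology in three steps. He finds a jump on the classifying stack of a degenerating finite flat group scheme, amplifies it by taking powers of the group, and transfers it to a smooth projective family by the Godeaux–Serre construction. The transfer goes back to Serre [Se]; see also [ABM].

We apply this idea to a group scheme $G$ over a projective base $S$ of dimension $d$. The approximating family $X$ can then be chosen finite over $S$, so an ample line bundle on $S$ stays ample on $X$. The problem becomes one of finding positivity in the cohomology of $G$ modulo $\pi$.

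For Theorem A, the base $S$ is a compact unitary Shimura variety. It carries a $p$-divisible group whose Lie algebra modulo $p$ has a summand $Q$ such that the Frobenius pullback $F^*Q$ contains an ample line bundle. The Koszul complex relates $F^*Q\subset\operatorname{Sym}^pQ$ to the exterior powers of $Q$. This relation also underlies Petrov's characteristic class in [P1]. We realize each exterior power of $Q$ in the *first* cohomology of a group scheme, using exterior powers of $p$-divisible groups in the spirit of Hedayatzadeh [He]. This is what gives the optimal degree $p$.

## 2. A relative Godeaux–Serre construction

Let $S$ be a family of dimension $d\ge1$ over $R$. Let $G$ be a finite locally free commutative group scheme over $S$, with sheaf of functions $\mathcal A$. On $S_k$ we have the standard cochain complex

$$C(G)=[\mathcal O_{S_k}\to\mathcal A_k\to\mathcal A_k^{\otimes2}\to\cdots].$$

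Its first differential is zero, so $C(G)=\mathcal O_{S_k}\oplus C^+(G)$, with $C^+(G)$ in degrees $\ge1$. The sheaf $\mathcal H^1(C(G))$ consists of the primitive elements of $\mathcal A_k$.

Write $BG_k=[S_k/G]$. For a line bundle $M$ on $S_k$, flat descent gives

$$H^i(BG_k,M)=\mathbb H^i(S_k,C(G)\otimes M).$$

By the Eilenberg–Zilber theorem there is a homotopy equivalence

$$C(G\times_SG')\simeq C(G)\otimes C(G').\tag{2.1}$$

**Proposition 2.1.** *Let $L$ be a line bundle on $S$. There are a family $X$ of dimension $d$ over $R$ and a finite morphism $g:X\to S$ such that*

$$H^i(X_k,g^*L^{-1})\cong\mathbb H^i(S_k,C(G)\otimes L^{-1})\qquad\text{for } i<d.$$

*Proof.* **Step 1: an action that is free outside high codimension.** Let $\mathcal V=\mathcal O_S\oplus\mathcal A$ be the sum of the trivial and regular representations, and let $\rho$ be its rank. Let $P\to S$ be the bundle of lines in $\mathcal Hom(\mathcal O_S^{\rho+d},\mathcal V)$, and let $c$ be its relative dimension. The surjective homomorphisms form a $G$-stable open subset $U\subset P$. Its complement has codimension $d+1$ in every fibre.

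The action on $U$ is free. Indeed, suppose a scheme-valued point $\gamma$ of $G$ fixes the line spanned by a surjection. Then $\gamma$ acts on $\mathcal V$ by a scalar. The trivial summand forces this scalar to be $1$, and the regular representation is faithful.

By [SGA3, Exp. V, Thm. 4.1 and Rem. 5.1], the quotient $Z=P/G$ is projective over $S$ and $q:P\to Z$ is finite and surjective; see also [Ko, Thm. 3.3]. Moreover, $U$ is a $G$-torsor over the open subset $Z^\circ=q(U)$. Hence $Z^\circ$ is smooth over $R$ of relative dimension $c+d$. The fibres of $Z\to S$ have dimension $c$, and $\dim(Z\setminus Z^\circ)_k<c$.

**Step 2: cutting down.** Embed $Z$ in a projective space over $R$. The line bundle $\mathcal N=q^*\mathcal O_Z(\ell)$ is ample and $G$-linearized. By Serre duality and Serre vanishing, we can choose $\ell\ge d$ so large that

$$H^b(P_k,\mathcal A^{\otimes a}\otimes M\otimes\mathcal N^{-j})=0\tag{2.2}$$

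for $0\le a,b<c+d$, all $j\ge1$, and $M\in\{\mathcal O,L^{-1}\}$. Here we omit pullbacks from the notation.

Choose $c$ general forms of degree $\ell$ over $k$. Their common zero locus in $Z_k$ lies in $Z^\circ_k$, and by Bertini it is smooth of dimension $d$.

This locus is also finite over $S_k$. To see this, suppose that after $j<c$ cuts all fibres have dimension at most $c-j$. Vanishing on a given irreducible projective variety of positive dimension imposes at least $\ell+1>d$ conditions on forms of degree $\ell$. Since $\dim S_k=d$, a general form vanishes on no $(c-j)$-dimensional component of any fibre. So the next cut lowers the bound on the fibre dimension by one.

Lift the forms to $R$, and let $X\subset Z$ be their zero locus. By properness, $X$ lies in $Z^\circ$ and is finite over $S$. By the Jacobian criterion, $X$ is smooth over $R$ along $X_k$, hence everywhere.

**Step 3: cohomology.** Put $Y=q^{-1}(X)$, so that $X=[Y/G]$. The scheme $Y_k$ has codimension $c$ in the smooth variety $P_k$ and is cut out by $c$ invariant sections of $\mathcal N$. Therefore $\mathcal O_{Y_k}$ has an equivariant Koszul resolution whose $j$-th term is a sum of copies of $\mathcal N^{-j}$, for $0\le j\le c$.

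The groups in (2.2) are the $E_1$-terms of the descent spectral sequence for $P_k\to[P_k/G]$. Hence

$$H^n([P_k/G],M\otimes\mathcal N^{-j})=0\qquad(n<c+d,\ j\ge1).$$

The Koszul resolution now gives, for $i<d$,

$$H^i(X_k,M)\cong H^i([P_k/G],M)\cong H^i(BG_k,M).$$

The second isomorphism holds because $[P_k/G]\to BG_k$ is a projective bundle.

Taking $M=L^{-1}$ gives the stated formula. Taking $M=\mathcal O$ gives $H^0(X_k,\mathcal O)=k$, so the fibres of $X$ are geometrically connected. ∎

**Corollary 2.2.** *Suppose $L$ is ample on $S$ and $\mathbb H^\delta(S_k,C^+(G)\otimes L^{-1})\ne0$ for some $\delta<d$. Then for every $N$ there are a family $X$ of dimension $d$ over $R$ and an ample line bundle $L_X$ on $X$ with*

$$h^i(X_k,L_X^{-1})\ge N\qquad(\delta\le i<d).$$

*Proof.* We have $C(\mathbf Z/p)\simeq\bigoplus_{j\ge0}\mathcal O_{S_k}[-j]$. By (2.1), the complex $C(G^N\times\mathbf Z/p)$ contains $\bigoplus_{j\ge0}C^+(G)^{\oplus N}[-j]$ as a direct summand up to homotopy. Apply Proposition 2.1 to $G^N\times\mathbf Z/p$ and put $L_X=g^*L$. This is ample because $g$ is finite. ∎

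## 3. The base for Theorem A

Write $\mathbf Z_{p^2}=W(\mathbf F_{p^2})$, and let $F$ denote absolute Frobenius. For a $p$-divisible group $\Gamma$ we use the covariant Hodge sequence

$$0\to\omega_{\Gamma^\vee}\to H\to\operatorname{Lie}\Gamma\to0 .$$

If the base is a $W$-scheme and $\mathbf Z_{p^2}$ acts on $\Gamma$, then $H=H_0\oplus H_1$, according to the two embeddings $\mathbf Z_{p^2}\to W$.

**Proposition 3.1.** *For every $d\ge1$ there are a family $S$ of dimension $d$ over $W$ and a $p$-divisible group $\Gamma$ over $S$ with $\mathbf Z_{p^2}$-action such that:*

1. *$H_0$ and $H_1$ have rank $d+1$, and $\omega:=\omega_{\Gamma^\vee}$ is a line subbundle of $H_1$;*
2. *$F^*H_0\cong H_1$ on $S_k$;*
3. *$\omega$ is ample;*
4. *the fibres of $\Gamma$ over $S_k$ are connected.*

*Proof.* We use a unitary Shimura variety with the signature studied in [HT].

**The datum.** Choose a real quadratic field $E^+$ in which $p$ is inert, and an imaginary quadratic field $E_0$ in which $p$ splits. Put $E=E^+E_0$. Then $p\mathcal O_E=\mathfrak p\bar{\mathfrak p}$, and both completions are isomorphic to $\mathbf Z_{p^2}$.

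Choose $\xi\in\mathcal O_{E_0}$ prime to $p$ with $\bar\xi=-\xi$. Choose $\alpha\in\mathcal O_{E^+}$ prime to $p$ with opposite signs at the two real places. On $\mathcal O_E^{d+1}$ consider the alternating form

$$\langle x,y\rangle=\operatorname{Tr}_{E/\mathbf Q}\big(\xi(\alpha x_0\bar y_0+x_1\bar y_1+\dots+x_d\bar y_d)\big).$$

It is perfect at $p$ and defines a PEL datum of type A that is unramified at $p$. We can label the embeddings of $E$ so that $\tau_0,\tau_1$ agree on $E_0$ and so that

$$\tau_0,\ \tau_1,\ \bar\tau_0,\ \bar\tau_1\quad\text{have multiplicities}\quad d+1,\ d,\ 0,\ 1$$

in the Lie algebra. The field $E$ is Galois over $\mathbf Q$ and contains the reflex field. After fixing $E\subset\mathbf C$ and $\mathcal O_E\to W$, we regard the four embeddings as maps $\mathcal O_E\to W$. Then $\tau_0$ and $\tau_1$ induce the same prime, say $\mathfrak p$.

For a sufficiently small level structure prime to $p$, the associated moduli problem is represented by a nonempty smooth quasi-projective $W$-scheme. Its relative dimension is $(d+1)\cdot0+d\cdot1=d$. If $A$ is the universal abelian scheme, then $\lambda=(\det\operatorname{Lie}A)^{-1}$ is ample. For these facts see [Kw, §5] and [Lan, Thm. 1.4.1.11, Cor. 7.2.3.10, Thm. 7.2.4.1]. They include $p=2$, since the datum is of type A.

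**Properness.** We use the valuative criterion and semistable reduction. The cocharacter group of the toric part of a semistable reduction is a projective $\mathcal O_E$-module, say of rank $t$. Each of the four embeddings then occurs in the Lie algebra with multiplicity at least $t$. Since $\bar\tau_0$ does not occur, $t=0$. So the reduction is good, and the endomorphisms, polarization and level structure extend.

Let $S$ be a connected component of the moduli scheme. It is smooth and projective. Its fibres are geometrically connected because $W$ is strictly henselian. Put $\Gamma=A[\mathfrak p^\infty]$. Then $H_i$ is the $\tau_i$-part of $H_1^{\mathrm{dR}}(A/S)$, and (1) follows from the multiplicities.

**Proof of (2).** Over $S_k$, Verschiebung and Frobenius induce maps $\varphi:F^*H\to H$ and $\psi:H\to F^*H$. They satisfy

$$\ker\varphi=\operatorname{im}\psi=F^*\omega,\qquad\ker\psi=\operatorname{im}\varphi.$$

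Both maps interchange the indices $0$ and $1$. Since $\omega\subset H_1$, the map $\varphi:F^*H_0\to H_1$ is an isomorphism.

**Proof of (3).** The same identities give an exact sequence

$$0\to F^*\omega\to F^*H_1\to H_0\to F^*\omega\to0 .$$

Thus $\det H_1\cong(\det H_0)^p$ and $\det H_0\cong(\det H_1)^p$ on $S_k$, so both determinants are torsion there. The polarization identifies the $\bar\tau_1$-part of $\operatorname{Lie}A$ with $\omega^{-1}$. Hence

$$\operatorname{Lie}A\cong H_0\oplus(H_1/\omega)\oplus\omega^{-1},\qquad\lambda\cong\omega^2\otimes(\det H_0\otimes\det H_1)^{-1}.$$

Therefore $\omega$ is ample on $S_k$, and so on $S$.

**Proof of (4).** Consider a geometric point of $S_k$ with residue field $\kappa$. A nonzero étale part of $\Gamma$ would contribute a nonzero free $\mathbf Z_{p^2}\otimes\kappa$-module to $\omega_{\Gamma^\vee}$. This is impossible, since $\omega\subset H_1$. ∎

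## 4. Exterior powers and their cohomology

Keep $S$ and $\Gamma$ as in Proposition 3.1, and let $\widehat S$ be the $p$-adic completion of $S$. A $p$-divisible group over $\widehat S$ with connected fibres is *formal*: modulo each power of $p$ it is a formal Lie group [Me, Ch. II].

We recall what we need about displays [Zi]. Let $D$ be a $p$-adically complete ring, let $\sigma$ be the Frobenius of $W(D)$, and let $I=\ker(W(D)\to D)$.

A display is a quadruple $(P,\operatorname{Fil}P,\Phi,\Phi_1)$, where $P$ is a finite projective $W(D)$-module and $\Phi:P\to P$ and $\Phi_1:\operatorname{Fil}P\to P$ are $\sigma$-linear. One has $\Phi=p\Phi_1$ on $\operatorname{Fil}P$. A *normal decomposition* is a decomposition

$$P=P'\oplus P'',\qquad\operatorname{Fil}P=P'\oplus IP''.$$

Given one, the map $\Psi=\Phi_1|_{P'}\oplus\Phi|_{P''}$ has bijective linearization $\Psi^\sharp:\sigma^*P\to P$. Conversely, every such triple $(P',P'',\Psi)$ defines a display, with $\Phi=p\Psi$ on $P'$ and $\Phi=\Psi$ on $P''$.

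The display is *nilpotent* if the component $P'\to\sigma^*P'$ of $(\Psi^\sharp)^{-1}$ is nilpotent modulo $I+pW(D)$ under Frobenius-twisted iteration.

**Theorem (Zink [Zi], Lau [Lau, Thm. 1.1]).** *For every prime $p$ and every $p$-adically complete ring $D$, nilpotent displays over $D$ are equivalent to formal $p$-divisible groups over $\operatorname{Spf}D$. The equivalence is compatible with base change, and identifies $P/IP\to P/\operatorname{Fil}P$ with $H\to\operatorname{Lie}$.*

**Proposition 4.1.** *For $1\le a\le d+1$ there is a formal $p$-divisible group $\Gamma_a$ over $\widehat S$ with*

$$\operatorname{Lie}\Gamma_a\cong\Lambda^aH_0\oplus\Lambda^a(H_1/\omega).$$

*Proof.* Let $\operatorname{Spf}D\subset\widehat S$ be an affine open, and let $P$ be the display of $\Gamma$ over $D$. The ring $W(D)$ is a $\mathbf Z_{p^2}$-algebra compatibly with Frobenius. So the $\mathbf Z_{p^2}$-action on $\Gamma$ gives a decomposition $P=P_0\oplus P_1$, and $\Phi,\Phi_1$ interchange the indices. Define

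$$P^{(a)}=\Lambda^aP_0\oplus\Lambda^aP_1,\qquad\Phi^{(a)}=\Lambda^a\Phi,$$

$$\operatorname{Fil}P^{(a)}=\ker\big(P^{(a)}\to\Lambda^aH_0\oplus\Lambda^a(H_1/\omega)\big).$$

We claim that these data, with $\Phi^{(a)}_1=\Phi^{(a)}/p$, form a nilpotent display. Division by $p$ is unambiguous because $D$, and hence $W(D)$, is $p$-torsion free.

Since $W(D)$ is $I$-adically complete, a splitting of $\omega\subset H_1$ lifts to a decomposition $P_1=P'\oplus P_1''$ with $P'$ of rank one. Together with $P''=P_0\oplus P_1''$, this is a normal decomposition of $P$. Let $\Psi$ be the associated map.

Because $P'$ has rank one, $P^{(a)}$ is the direct sum of

$$P'^{(a)}=P'\otimes\Lambda^{a-1}P_1''\qquad\text{and}\qquad P''^{(a)}=\Lambda^aP_0\oplus\Lambda^aP_1''.$$

We have $\operatorname{Fil}P^{(a)}=P'^{(a)}\oplus IP''^{(a)}$. The map $\Phi^{(a)}$ equals $p\,\Lambda^a\Psi$ on $P'^{(a)}$ and equals $\Lambda^a\Psi$ on $P''^{(a)}$. So our quadruple is the display attached to $(P'^{(a)},P''^{(a)},\Lambda^a\Psi)$.

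The inverse of $(\Lambda^a\Psi)^\sharp$ sends $P'^{(a)}\subset\Lambda^aP_1$ into $\sigma^*\Lambda^aP_0$. Its component $P'^{(a)}\to\sigma^*P'^{(a)}$ is therefore zero, and the display is nilpotent.

The definition of the display involved no choices and commutes with restriction to smaller affine opens. The corresponding formal $p$-divisible groups therefore glue, and so do the identifications of their Lie algebras. ∎

By Grothendieck's existence theorem, the Cartier dual of $\Gamma_a[p^n]$ is the completion of a finite locally free commutative group scheme $G_{a,n}$ over $S$. The inclusions $\Gamma_a[p^n]\subset\Gamma_a[p^{n+1}]$ give maps $G_{a,n+1}\to G_{a,n}$. Put

$$T_a=(\operatorname{Lie}\Gamma_a)|_{S_k},\qquad K_a=\varinjlim_nC^+(G_{a,n}).$$

**Lemma 4.2.** *We have $\mathcal H^m(K_a)\cong\Lambda^mT_a$ for all $m\ge1$. Locally on $S_k$, the complex $K_a$ is obtained from a complex of $k$-vector spaces by tensoring with $\mathcal O_{S_k}$.*

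*Proof.* The coalgebra of functions on $G_{a,n}$ is dual to the algebra of functions on $\Gamma_a[p^n]$. Hence $C(G_{a,n})$ is dual to the bar complex of that augmented algebra.

On a small affine open $\operatorname{Spec}D\subset S_k$, identify $\Gamma_a$, as a pointed formal scheme, with $\operatorname{Spf}D[[x_1,\dots,x_g]]$. The subschemes $\Gamma_a[p^n]$ are cofinal with the infinitesimal neighbourhoods of the origin. So $\varinjlim_nC(G_{a,n})$ is the graded dual of the bar complex of the augmented algebra $D[x_1,\dots,x_g]$. This proves the second assertion.

The cohomology of this complex, with its cup product, is $\operatorname{Ext}^*_{D[x_1,\dots,x_g]}(D,D)$. By the Koszul resolution, it is the exterior algebra on

$$\operatorname{Ext}^1=\big((x)/(x)^2\big)^\vee=T_a|_{\operatorname{Spec}D}.$$

Neither this identification of $\mathcal H^1$ nor the cup product depends on the coordinates. So the local isomorphisms glue. ∎

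## 5. Proof of Theorem A

Fix $d\ge p+1$ and keep the notation of Section 4. All sheaves and cohomology groups in this section are on $S_k$. Put $Q=H_0|_{S_k}$. We use two facts.

- For $1\le a\le p$, the bundle $\Lambda^aQ$ is a direct summand of $T_a$, by Proposition 4.1.
- By Proposition 3.1 we have $\omega\subset H_1\cong F^*Q$. The $p$-th power map embeds $F^*Q$ in $\operatorname{Sym}^pQ$. Hence

$$H^0(\operatorname{Sym}^pQ\otimes\omega^{-1})\ne0.\tag{5.1}$$

A *word of length $r$* is a bundle $T_{a_1}\otimes\dots\otimes T_{a_r}$ with $1\le a_j\le p$. The word of length $0$ is $\mathcal O$. Define

$$\delta=\inf\{\,i+r:\ H^i(T\otimes\omega^{-1})\ne0\text{ for some word }T\text{ of length }r\ge1\,\}.$$

**Lemma 5.1.** *We have $\delta\le p$.*

*Proof.* Suppose $\delta>p$. We show by induction on $m\ge0$ that

$$H^i(\operatorname{Sym}^mQ\otimes T\otimes\omega^{-1})=0\tag{5.2}$$

for every word $T$ of length $r\ge0$, whenever $m+r\ge1$ and $i+m+r\le p$.

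For $m=0$ this is the assumption $\delta>p$. For $m\ge1$ we use the Koszul complex, which is exact in every characteristic:

$$0\to\Lambda^mQ\to\dots\to\Lambda^2Q\otimes\operatorname{Sym}^{m-2}Q\to Q\otimes\operatorname{Sym}^{m-1}Q\to\operatorname{Sym}^mQ\to0 .$$

It reduces (5.2) to the vanishing of

$$H^{i+a-1}\big(\operatorname{Sym}^{m-a}Q\otimes\Lambda^aQ\otimes T\otimes\omega^{-1}\big)\qquad(1\le a\le m).$$

Here $\Lambda^aQ\otimes T$ is a direct summand of the word $T_a\otimes T$, which has length $r+1$. Also

$$(i+a-1)+(m-a)+(r+1)=i+m+r\le p.$$

So these groups vanish by induction, which proves (5.2).

The case $m=p$, $i=r=0$ of (5.2) contradicts (5.1). ∎

Choose a word $T=T_{a_1}\otimes\dots\otimes T_{a_r}$ with $r\ge1$ and $H^{\delta-r}(T\otimes\omega^{-1})\ne0$. Put $K=K_{a_1}\otimes\dots\otimes K_{a_r}$.

**Lemma 5.2.** *We have $\mathbb H^\delta(K\otimes\omega^{-1})\ne0$.*

*Proof.* By Lemma 4.2 and the Künneth formula,

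$$\mathcal H^m(K)\cong\bigoplus_{\substack{m_1+\dots+m_r=m\\ m_j\ge1}}\Lambda^{m_1}T_{a_1}\otimes\dots\otimes\Lambda^{m_r}T_{a_r}.$$

In particular, $\mathcal H^m(K)=0$ for $m<r$, and $\mathcal H^r(K)=T$. Consider the spectral sequence

$$E_2^{s,m}=H^s(\mathcal H^m(K)\otimes\omega^{-1})\Longrightarrow\mathbb H^{s+m}(K\otimes\omega^{-1}).$$

The nonzero term $E_2^{\delta-r,r}$ lies in the bottom row, so all differentials leaving it vanish.

Differentials entering it start at positions with $s+m=\delta-1$. At such a position $m\le\delta-1<p$, by Lemma 5.1. Each $\Lambda^{m_j}T_{a_j}$ is then a direct summand of $T_{a_j}^{\otimes m_j}$. Thus $\mathcal H^m(K)$ is a sum of direct summands of words of length $m$. Since $s+m<\delta$, the definition of $\delta$ gives $E_2^{s,m}=0$.

Hence $E_\infty^{\delta-r,r}=E_2^{\delta-r,r}\ne0$. ∎

On the noetherian scheme $S_k$, hypercohomology commutes with filtered colimits of complexes in nonnegative degrees. So for some $n$,

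$$\mathbb H^\delta\big(C^+(G_{a_1,n})\otimes\dots\otimes C^+(G_{a_r,n})\otimes\omega^{-1}\big)\ne0 .$$

Let $G=G_{a_1,n}\times_S\dots\times_SG_{a_r,n}$. By (2.1), the tensor product of the complexes $C^+(G_{a_j,n})$ is a direct summand of $C^+(G)$ up to homotopy. Therefore

$$\mathbb H^\delta(C^+(G)\otimes\omega^{-1})\ne0 .$$

The line bundle $\omega$ is ample on $S$, and $\delta\le p<d$. Corollary 2.2 now proves Theorem A. ∎

Comparing the result with (1.1) shows that in fact $\delta=p$.

## 6. Proof of Theorem B

### Counterexamples for $e\ge p$

We construct an explicit group scheme over $S=\mathbf P^d_R$. It is obtained by modifying a constant family along a varying subgroup of its special fibre, in the spirit of Moret-Bailly's families [MB].

Consider the Lubin–Tate formal group over $\mathbf Z_{p^2}\subset R$ with $[p](x)=px+x^{p^2}$. Its $p$-torsion is

$$J=\operatorname{Spec}R[x]/(x^{p^2}+px).$$

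The group law commutes with $x\mapsto\zeta x$ for $\zeta\in\mu_{p^2-1}$. So it has the form $x'+x''+h(x',x'')$, where $h$ has order at least $p^2$. Modulo $p$ we have $x'^{\,p^2}=x''^{\,p^2}=0$ on $J\times J$, and hence $h^p=0$, because $p^3>2p^2-2$. Writing $\Delta$ for the comultiplication, we see that $y=x^p$ satisfies

$$y^p=-px,\qquad\Delta(y)\equiv y\otimes1+1\otimes y\pmod p.\tag{6.1}$$

In particular, the antipode sends $y$ to $-y$ modulo $p$.

Let $\mathcal A_0$ be the sheaf of functions on $J^{d+1}\times S$ over $S$. Write $x_0,\dots,x_d$ for its coordinates and put $y_i=x_i^p$. Let $t_0,\dots,t_d$ be homogeneous coordinates on $S$. Define

$$\mathcal E=\ker\Big(\bigoplus_{i=0}^d\mathcal O_S\,y_i\xrightarrow{\ y_i\mapsto t_i\ }\mathcal O_S(1)\Big),\qquad\mathcal A=\mathcal A_0[\pi^{-1}\mathcal E]\subset\mathcal A_0[1/p].$$

**Lemma 6.1.** *If $e\ge p$, then $\mathcal A$ is a finite locally free commutative and cocommutative Hopf algebra over $\mathcal O_S$.*

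*Proof.* By symmetry, it suffices to check local freeness on the chart $t_0=1$. For $1\le i\le d$ put

$$D=R[t_1,\dots,t_d][x_0]/(x_0^{p^2}+px_0),\qquad D_i=D[x_i]/(x_i^{p^2}+px_i),$$

$$u_i=y_i-t_iy_0,\qquad z_i=u_i/\pi .$$

The $u_i$ form a basis of $\mathcal E$ on this chart.

For $0\le a,b<p$, the element $x_i^au_i^b$ is monic in $x_i$ of degree $a+pb$. These elements therefore form a $D$-basis of $D_i$. It follows that the $D$-span $M_i$ of the elements $x_i^az_i^b$, with $0\le a,b<p$, is free on them and contains $D_i$.

By (6.1) we have $u_i^p\in pD_i$. Since $e\ge p$, this gives $z_i^p\in D_i$. Hence $M_i$ is stable under multiplication by $z_i$. The relation $x_i^p=\pi z_i+t_iy_0$ then shows that it is stable under multiplication by $x_i$. Thus $M_i=D_i[z_i]$, and on this chart

$$\mathcal A=M_1\otimes_D\dots\otimes_DM_d .$$

This is finite free over $R[t_1,\dots,t_d]$, with a basis containing $y_0$.

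For a local section $u$ of $\mathcal E$, (6.1) gives

$$\Delta(u/\pi)\in(u/\pi)\otimes1+1\otimes(u/\pi)+(p/\pi)\,\mathcal A_0\otimes\mathcal A_0 .$$

Similarly, the antipode sends $u/\pi$ into $-u/\pi+\mathcal A_0$, and the counit kills $u/\pi$. So the Hopf structure of $\mathcal A_0[1/p]$ restricts to $\mathcal A$. ∎

Put $G=\operatorname{Spec}_S\mathcal A$. By (6.1), the natural map $\bigoplus_i\mathcal O_{S_k}y_i\to\mathcal A_k$ lands in the primitive elements. It kills $\mathcal E$, since $\mathcal E\subset\pi\mathcal A$. It is nonzero, since $y_0$ belongs to a basis on the chart above. So it induces a nonzero map $\mathcal O_{S_k}(1)\to\mathcal H^1(C(G))$, and

$$\mathbb H^1\big(S_k,C^+(G)\otimes\mathcal O(-1)\big)=H^0\big(S_k,\mathcal H^1(C(G))\otimes\mathcal O(-1)\big)\ne0 .$$

Corollary 2.2 with $\delta=1$ proves Theorem B(1). ∎

### Vanishing for $e\le p-1$

We use Teichmüller lifts of line bundles, as in Tanaka's Witt vector vanishing theorem [Ta], together with the ghost map.

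Put $Y=X_k$ and $M=L^{-1}$. Since $\dim Y\ge2$, we have $H^1(Y,M^{p^m})=0$ for $m\gg0$. By descending induction, it suffices to prove $H^1(Y,M)=0$ under the assumption

$$H^1(Y,M^{p^m})=0\qquad\text{for all }m\ge1.\tag{6.2}$$

Let $W_m(M)$ be the invertible $W_m\mathcal O_Y$-module whose transition functions are the Teichmüller lifts of those of $M$. There are exact sequences of abelian sheaves

$$0\to M^{p^m}\xrightarrow{V^m}W_{m+1}(M)\to W_m(M)\to0.\tag{6.3}$$

**Step 1: $H^1(W_m(M))\to H^1(M)$ is surjective for all $m$.** The ghost map

$$W_{m+1}(\mathcal O_X)\to\mathcal O_X,\qquad(a_0,\dots,a_m)\mapsto\sum_{i=0}^mp^ia_i^{p^{m-i}},$$

is a ring homomorphism. Since $e\le p-1$, we have

$$ie+p^{m-i}\ge ie+1+(m-i)(p-1)\ge me+1 .$$

So the ghost map sends vectors with all components in $\pi\mathcal O_X$ into $p^m\pi\mathcal O_X$. It therefore induces a ring homomorphism

$$\theta:W_{m+1}\mathcal O_Y\to\mathcal O_X/p^m\pi,\qquad\theta(V^ma)=p^ma .$$

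Let $\mathcal M$ be the base change of $W_{m+1}(M)$ along $\theta$. It is an invertible $\mathcal O_X/p^m\pi$-module lifting $M^{p^m}$. By flatness of $X$, we have $p^m\mathcal M\cong M^{p^m}$. Thus (6.3) maps to the exact sequence

$$0\to M^{p^m}\to\mathcal M\to\mathcal M/p^m\mathcal M\to0,$$

and the map on the left-hand terms is the identity.

The sheaf $\mathcal M/p^m\mathcal M$ is a successive extension of copies of $M^{p^m}$, so its $H^1$ vanishes by (6.2). The connecting map $H^1(W_m(M))\to H^2(M^{p^m})$ factors through this $H^1$ and is therefore zero. This holds for every $m\ge1$, which proves Step 1.

**Step 2: $H^1(W_m(M))=0$ for $m\gg0$.** Serre's additive map

$$W_m\mathcal O_Y\to\Omega^1_Y,\qquad(a_0,\dots,a_{m-1})\mapsto\sum_{i=0}^{m-1}a_i^{p^{m-1-i}-1}\,da_i,$$

has kernel equal to the image of the componentwise $p$-th power map on $W_m\mathcal O_Y$ [Se, §7]. Multiplying a Witt vector by $[g^p]$ multiplies its image by $g^{p^m}$. We obtain an exact sequence

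$$0\to W_m(M)\to W_m(M^p)\to\Omega_Y^1\otimes M^{p^m}.$$

For $m\gg0$ the last sheaf has no nonzero global sections. Then $H^1(W_m(M))$ injects into $H^1(W_m(M^p))$. The latter group vanishes by (6.2), because $W_m(M^p)$ is a successive extension of $M^p,\dots,M^{p^m}$.

Steps 1 and 2 give $H^1(Y,M)=0$. This proves Theorem B(2). ∎

## 7. Proof of Corollary C

Put $Y=X_k$, so that $\dim Y=p+1$.

(1) By (1.1) and Serre duality, $H^i(Y,K_Y\otimes L)=0$ for $i\ge2$. On $X_\eta$, all higher cohomology of $K_{X_\eta}\otimes L$ vanishes by Kodaira's theorem. Since the Euler characteristic is constant,

$$h^0(Y,K_Y\otimes L)-h^0(X_\eta,K_{X_\eta}\otimes L)=h^1(Y,K_Y\otimes L)=h^p(Y,L^{-1})\ge N .$$

(2) The group $\bigoplus_{i+j=p}H^j(Y,\Omega_Y^i\otimes L^{-p^m})$ is nonzero for $m=0$ and zero for $m\gg0$. Take the largest $m$ for which it is nonzero, and put $M=L^{-p^m}$.

By maximality of $m$, the projection formula and the Hodge spectral sequence,

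$$\mathbb H^p(Y,F_*\Omega_Y^\bullet\otimes M)=0.$$

The group $\mathbb H^p(Y,\tau_{<p}F_*\Omega_Y^\bullet\otimes M)$ injects into this one, so it also vanishes. By [DI, Thm. 2.1],

$$\tau_{<p}F_*\Omega_Y^\bullet\simeq\bigoplus_{i<p}\Omega^i_Y[-i].$$

Hence $H^{p-i}(Y,\Omega^i_Y\otimes M)=0$ for all $i<p$. The remaining summand $H^0(Y,\Omega^p_Y\otimes M)$ must be nonzero. A nonzero element gives an injection $L^{p^m}\hookrightarrow\Omega^p_Y$. ∎

## References

[ABM] B. Antieau, B. Bhatt, A. Mathew, *Counterexamples to Hochschild–Kostant–Rosenberg in characteristic p*, Forum Math. Sigma 9 (2021).

[AS] P. Achinger, J. Suh, *Some refinements of the Deligne–Illusie theorem*, arXiv:2003.09857.

[Bh] B. Bhatt, *Cohen–Macaulayness of absolute integral closures*, arXiv:2008.08070.

[BM+] B. Bhatt, L. Ma, Zs. Patakfalvi, K. Schwede, K. Tucker, J. Waldron, J. Witaszek, *Globally +-regular varieties and the minimal model program for threefolds in mixed characteristic*, arXiv:2012.15801.

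[DI] P. Deligne, L. Illusie, *Relèvements modulo p² et décomposition du complexe de de Rham*, Invent. Math. 89 (1987), 247–270.

[He] S. M. H. Hedayatzadeh, *Exterior powers of Barsotti–Tate groups*, arXiv:1009.2460.

[HT] M. Harris, R. Taylor, *The geometry and cohomology of some simple Shimura varieties*, Ann. of Math. Studies 151, 2001.

[IY] R. Ishizuka, S. Yoshikawa, *Hodge–Tate splitting and Akizuki–Nakano vanishing in positive characteristic*, arXiv:2609.00567.

[Ko] C. Kothari, *Arbitrarily large jumps in the de Rham and Hodge cohomology of families in characteristic p*, arXiv preprint (2023), version of December 2024.

[Kw] R. Kottwitz, *Points on some Shimura varieties over finite fields*, J. Amer. Math. Soc. 5 (1992), 373–444.

[Lan] K.-W. Lan, *Arithmetic compactifications of PEL-type Shimura varieties*, London Math. Soc. Monographs 36, 2013.

[Lau] E. Lau, *Displays and formal p-divisible groups*, Invent. Math. 171 (2008), 617–628.

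[LR] N. Lauritzen, A. P. Rao, *Elementary counterexamples to Kodaira vanishing in prime characteristic*, Proc. Indian Acad. Sci. Math. Sci. 107 (1997), 21–25.

[MB] L. Moret-Bailly, *Familles de courbes et de variétés abéliennes sur P¹*, Astérisque 86 (1981).

[Me] W. Messing, *The crystals associated to Barsotti–Tate groups*, Lecture Notes in Math. 264, 1972.

[Mu] S. Mukai, *Counterexamples to Kodaira's vanishing and Yau's inequality in positive characteristics*, Kyoto J. Math. 53 (2013), 515–532.

[P1] A. Petrov, *Non-decomposability of the de Rham complex and non-semisimplicity of the Sen operator*, arXiv:2302.11389.

[P2] A. Petrov, *Decomposition of de Rham complex for quasi-F-split varieties*, preprint (2025).

[Ra] M. Raynaud, *Contre-exemple au "vanishing theorem" en caractéristique p > 0*, in *C. P. Ramanujam, a tribute*, 1978, 273–278.

[Se] J.-P. Serre, *Sur la topologie des variétés algébriques en caractéristique p*, Symposium internacional de topología algebraica, Mexico, 1958, 24–53.

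[SGA3] M. Demazure, A. Grothendieck, *Schémas en groupes I*, Lecture Notes in Math. 151, 1970.

[Ta] H. Tanaka, *Vanishing theorems of Kodaira type for Witt canonical sheaves*, Selecta Math. 28 (2022).

[To] B. Totaro, *The failure of Kodaira vanishing for Fano varieties, and terminal singularities that are not Cohen–Macaulay*, J. Algebraic Geom. 28 (2019), 751–771.

[Zi] T. Zink, *The display of a formal p-divisible group*, Astérisque 278 (2002), 127–248.
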